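\documentclass{elsarticle}
\usepackage{amsfonts,amssymb,amsmath,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\NS}{\mathbb{NS}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\dist}{\rho}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\accept}{\textsc{Accept}}
\newcommand{\reject}{\textsc{Reject}}

\begin{document}
\begin{frontmatter}

\title{Testing Convex Bodies in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This work studies the problem of testing whether a set in $\R^n$ is convex, given
membership queries and uniform samples from the set, with distance measured relative
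to its volume. Rademacher and Vempala introduced this problem in 2004 and gave a tester
of complexity exponential in $n$, leaving open whether polynomial complexity is possible.
We show that it is: ${\rm poly}(n/\eps)$ oracle calls and time suffice. The proof smooths
the set and self-corrects it by a weighted vote among tangent planes. As a consequence,
log-concavity of a density on $\R^n$ is testable in polynomial time from samples and evaluations.
\end{abstract}

\end{frontmatter}

\section{Introduction}

A property tester inspects a small part of an object, and must distinguish objects that
have a given property from those that are far from having it \cite{RS96,GGR98}. Testers
are most useful when they are much cheaper than learning the object. Convexity in high
dimension is a natural case to consider. The polynomial-time algorithms for sampling and
volume computation \cite{DFK91,LV06} assume that their input is convex, and one would like
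to check this assumption. Learning the input is not an option, since learning a convex body
in $\R^n$ from samples and membership queries takes $2^{\Omega(\sqrt n)}$ oracle calls \cite{GR09}.

We work in the model of Rademacher and Vempala \cite{RV04}. The input is a measurable set
$S\subseteq\R^n$ with $0<\vol(S)<\infty$. A \emph{membership oracle} reports whether a
given point is in $S$, and a \emph{random oracle} returns an independent uniform point of $S$.
The distance of $S$ from convexity is
\[
\dist(S)=\inf\left\{\frac{\vol(S\,\triangle\,C)}{\vol(S)} : C\subseteq\R^n\text{ convex}\right\}.
\]

\begin{definition}
\label{defn:tester}
A $q$-query $\eps$-tester for convexity is a randomized algorithm that makes at most $q$
calls to the two oracles and has the following properties:
\begin{itemize}
\item every convex $S$ leads to \accept{} with probability at least $\frac23$;
\item every $S$ with $\dist(S)\geq\eps$ leads to \reject{} with probability at least $\frac23$.
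\end{itemize}
\end{definition}

The question left open in \cite{RV04} is whether $q$ can be polynomial in $n$ and $1/\eps$.\\

\noindent{\bf Remark on the model:} Nothing is assumed about the position, scale, or
regularity of $S$. Running times count arithmetic operations on reals and draws of standard
random variables.

\subsection{Related Work: Convexity Testing and Self-Correction}

The tester of \cite{RV04} uses ${\rm poly}(n)(c/\eps)^n$ oracle calls, and we know of no earlier
subexponential bound in this model. The same paper shows that checking random line segments
needs exponentially many calls, and conjectures that checking random two-dimensional sections needs only
polynomially many. Blais and Bommireddi \cite{BB20} strengthened the lower bound for segments and
extended it to convex hulls of random points. Our tester is of a different kind, and we do not
decide the conjecture about that particular two-dimensional test.

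Convexity of sets and of functions has also been studied under the Gaussian
distribution \cite{CFSS17,CDNSW25,FMMN25}. There, distance is measured by a known
log-concave distribution that the tester can sample. In the present model the only available
distribution is the uniform one on $S$, and its log-concavity is the very property in question.
Most of our work goes into resolving this circularity.

We take smoothing and noise sensitivity from the analysis by Hanneke and Yang \cite{HY17} of testing piecewise functions,
which builds on the tester for unions of intervals in \cite{BBBY12}; related smoothing
arguments for surface area appear in \cite{KNOW14,Nee14}. They smooth the input with a kernel, let
each point vote for the member of a base class that fits best near it, and assemble the winners into
a corrected function. Because the smoothed quantities are Lipschitz, each defect is surrounded by
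a region that random local measurements can find. Our correction step resembles their vote, with affine functions as the base class.
Each point votes for the tangent plane to the negative logarithm of the smoothed
indicator of $S$. The new difficulty is that a tangent plane has an effect far from the point
that votes for it, so that locally consistent votes may conflict globally.
The Tietze--Nakajima theorem \cite{Tie28,Nak28} says that a closed, connected,
locally convex set is convex. We need a version that tolerates an inverse-polynomial fraction of exceptions.

Several other ingredients are borrowed. Comparing a Jacobian determinant with a divergence is
the standard mass transport route to functional inequalities \cite{McC97,CE02}.
The variational problem in Lemma~\ref{lem:vote} is modeled on the one for moment measures \cite{CEK15},
and the second step of its analysis is H\"ormander's $L^2$ argument \cite{Hor65} for the
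Brascamp--Lieb inequality \cite{BL76}. Poincar\'e-type inequalities were used for testing
monotonicity of Lipschitz functions in \cite{FP23}. We move through a sequence of nearby distributions,
as in \cite{DFK91}, and the sequence is Eldan's stochastic localization \cite{Eld13} in the Bayesian form of \cite{EM22}.
Finally, using coupled chains to diagnose mixing goes back at least to \cite{Joh96}, and our
discretization bound is the argument of \cite{Dal17}.

\subsection{Tools from Geometry and Analysis}

Let $B_r$ be the closed Euclidean ball of radius $r$ about the origin, let $G$ denote a standard
Gaussian vector, and let $\clip(a)=\min\{1,\max\{0,a\}\}$. We write $\Phi_\#P$ for the image
of a measure $P$ under a map $\Phi$, and identify densities with their measures. We use Pr\'ekopa's
theorem that marginals and convolutions preserve log-concavity \cite{Pre73}, and the following results.

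\medskip\noindent{\bf (T1) Transport} \cite{McC97}, \cite[Chapters 2 and 4]{Vil03}.
If $P,Q$ are compactly supported probability measures and $P$ has a density, then
$(\nabla g)_\#P=Q$ for some Lipschitz convex $g$. If $\phi:\R^n\to\R$ is convex and
$(\nabla\phi)_\#p=q$ for integrable densities $p,q$, then $p=q(\nabla\phi)\det D^2\phi$ almost everywhere on
$\{p>0\}$. Here $D^2\phi$ is the Alexandrov Hessian, which is the almost everywhere limit of the Hessians of the mollifications of $\phi$.

\medskip\noindent{\bf (T2) Isoperimetry} \cite{LS93}.
If $\nu$ is a log-concave probability measure on a convex body of diameter $D$, and $z$ is
Lipschitz with median $z_0$, then $\E_\nu|z-z_0|\leq D\,\E_\nu|\nabla z|$.

\medskip\noindent{\bf (T3) Diffusions} \cite{BGL14,Wan14,KM17}.
Let $K$ be a convex body with smooth boundary, and let $U$ be smooth with $\nabla^2U\succeq-\kappa I$ on $K$, where $\kappa\geq 0$.
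Let $P_s$ be the Markov semigroup generated by $\Lop=\Delta-\nabla U\cdot\nabla$ with Neumann boundary conditions.
It is reversible for the probability measure proportional to $e^{-U}\ind_K$. With expectations
under that measure, all bounded $\phi$ and all $k$ in the domain of $\Lop$ satisfy
\[
\|\nabla P_s\phi\|_\infty\leq\|\phi\|_\infty\sqrt{\kappa+1/s},
\qquad
\E(\Lop k)^2\geq\E\big[\nabla k^{\top}\nabla^2U\,\nabla k\big].
\]

\medskip\noindent{\bf (T4) Rounding and sampling} \cite{KLS95,LV06}.
A convex body whose uniform distribution has mean $0$ and covariance $I$ contains $B_1$, is
contained in $B_{n+1}$, and has $\E|x|^4=O(n^2)$. Given membership access to a convex set $S$ with
$B_{1/2}\subseteq S\subseteq B_{3n}$, and an explicit convex $V$ with $|V|\leq A$ on $B_{3n}$,
one can sample the density proportional to $e^{-V}\ind_S$ to total variation error $\tau$ in time ${\rm poly}(n,A,1/\tau)$.

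\subsection{Main Results}

Our first result answers the question above. Sections~\ref{sec:ns} and~\ref{sec:correct}
develop the structural part of its proof, and Section~\ref{sec:tester} gives the tester.

\begin{theorem}
\label{thm:main}
For every $n\geq1$ and $\eps\in(0,1/2)$, there is a $q$-query $\eps$-tester for convexity in $\R^n$
with $q=(n/\eps)^{O(1)}$. Its running time is also $(n/\eps)^{O(1)}$.
\end{theorem}

Thus testing convex bodies takes polynomially many calls, although learning them takes $2^{\Omega(\sqrt n)}$.
The tester is adaptive and has two-sided error. The exponent is a large numerical constant, which we have not tried to optimize.

Our second result concerns densities. It is proved by a reduction in Section~\ref{sec:density}.

\begin{theorem}
\label{thm:density}
Let $\eps\in(0,1/2)$, and let $p$ be a probability density on $\R^n$, accessed through independent samples and through
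evaluations of an unknown positive multiple of $p$. There is an algorithm running in time $(n/\eps)^{O(1)}$ that,
with probability at least $\frac23$, accepts if $p$ is log-concave, and rejects if $p$ is at total
variation distance at least $\eps$ from every log-concave density.
\end{theorem}

\section{Noise Sensitivity and Local Convexity}
\label{sec:ns}

In this section and the next, $S\subseteq B_{3n}$ has positive volume. Set
\[
\sigma=\frac{10^{-5}\eps}{n^{3/2}},\quad
M=\left\lceil\frac{c_0n}{\eps}\right\rceil^{12},\quad
\alpha=M^{-45},\quad \ell=3\ln\frac1\alpha,\quad \eta=M^{-c}.
\]
Here $c$ and then $c_0$ are sufficiently large numerical constants. We write $a\lesssim b$ if
$a\leq M^{C}b$ for a numerical constant $C$ that \emph{does not depend on $c$}. For instance,
$e^\ell\lesssim1$. A bound $a\lesssim\eta^{r}$ with fixed $r>0$ makes $a$ smaller than any prescribed power of $1/M$, once $c$ is large.

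Define the smoothed indicator and its negative logarithm by
\[
u(x)=\P(x+\sigma G\in S),\qquad F(x)=-\ln u(x)\geq0 .
\]
Let $\mu$ be the law of $Y+\sigma G$ for $Y$ uniform on $S$; it has density $u/\vol(S)$.
The \emph{noise sensitivity} of $S$ is
\begin{equation}
\label{eqn:ns}
\NS(S)=\mu(\R^n\setminus S)=\frac{1}{\vol(S)}\int_{S}(1-u).
\end{equation}
The function $|x|^2/(2\sigma^2)-F(x)$ is the log-Laplace transform, evaluated at $x/\sigma^2$, of a measure on $B_{3n}$.
Its derivatives are therefore rescaled cumulants of bounded variables. In operator norm, this gives
\begin{equation}
\label{eqn:smooth}
|\nabla F(0)|\leq M,\qquad \|\nabla^2F\|\leq M,\qquad\|\nabla^3F\|\leq M
\end{equation}
on all of $\R^n$. In particular $|\nabla F|\leq3M^2$ on $B_{2M}$. The Gaussian tail bound also gives $\{F\leq\ell\}\subseteq B_{M/2}$.

The failure of the tangent plane at $x$ to support $F$ locally is measured by
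\[
v(x)=\max\{0,-\lambda_{\min}(\nabla^2F(x))\}.
\]
This function is bounded by $M$ and is $M$-Lipschitz. Call $x$ \emph{$s$-regular} if $u(x)\geq s^3$ and $v(x)\leq s$.

We also need a measure of connectedness. For $t\geq0$ and $\theta\in\R^n$, let
$V_{t,\theta}(x)=t|x|^2/2-\theta\cdot x$, and let $\pi_{t,\theta}$ be the probability density proportional to $e^{-F-V_{t,\theta}}$.
If $X\sim\mu$ and $\theta=tX+\sqrt t\,G$, then $\pi_{t,\theta}$ is the conditional law of $X$ given $\theta$. Define
\[
\Gamma(\pi)=\sup\left\{\Var_\pi(z)-2M^5\,\E_\pi|\nabla z|^2 \;:\; z:\R^n\to[0,1]\text{ Lipschitz}\right\}\in[0,1].
\]
Let $N=M^{12}$ and $t_j=jM^{-4}$. For $1\leq j\leq N$, put $\Gamma_j=\E\,\Gamma(\pi_{t_j,\theta})$, where $\theta=t_jX+\sqrt{t_j}\,G$.

Two lemmas relate these quantities to convexity, one in each direction.

\begin{lemma}
\label{lem:yes}
If $S$ is convex and contains $B_{1/2}$, then $v\equiv0$, $\NS(S)\leq2\cdot10^{-5}\eps$, and
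$\mu(u\leq s)\leq3\sqrt s$ for all $s\in(0,1)$.
\end{lemma}
\begin{proof}
The first claim is Pr\'ekopa's theorem. For $|y|\leq1/2$ we have $(1-2|y|)S+y\subseteq S$.
Hence $\P(Y+y\notin S)\leq2n|y|$ for all $y$, and $\NS(S)\leq2n^{3/2}\sigma$.
Finally, let $r=\sigma(\sqrt n+\sqrt{2\ln(1/s)})$, so that $\P(\sigma|G|>r)\leq s$.
Since $S+B_r\subseteq(1+2r)S$, we get $\mu(u\leq s)\leq s+s(1+2r)^n$. By the choice of $\sigma$, $(1+2r)^n\leq2/\sqrt s$.
\end{proof}

\begin{lemma}
\label{lem:no}
Suppose that
\begin{enumerate}
\item[(a)] $\NS(S)\leq\eps/20$;
\item[(b)] for both $s\in\{\alpha,\eta\}$, the $s$-regular points have $\mu$-measure at least $1-s$;
\item[(c)] $\Gamma_j\leq3M^{-14}$ for all $1\leq j\leq N$.
\end{enumerate}
Then $\dist(S)<\eps/2$.
\end{lemma}

\section{Self-Correction}
\label{sec:correct}

This section proves Lemma~\ref{lem:no}. We start with a tiny ball on which $F$ is small, and enlarge it in
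polynomially many rounds, keeping it convex. Each enlargement may introduce \emph{holes}: regions where $F$ is
large, and about which $\mu$ tells us almost nothing. A direct estimate lets the holes grow in every round, and soon becomes
useless. The voting step, Lemma~\ref{lem:vote}, prevents this. It reduces the holes to a size that depends only on $\eta$,
and not on the errors of earlier rounds.

Until the final proof of the section, fix $V=V_{t,\theta}$ with
\begin{equation}
\label{eqn:admissible}
M^{-4}\leq t\leq M^8,\qquad|\theta|\leq M^{11}.
\end{equation}
For a convex body $K\subseteq B_M$, let $\nu_K$ be the probability density proportional to $e^{-V}\ind_K$.
For $\lambda>0$, define the cutoff $\chi_\lambda=\clip(2-2v/\lambda)$. It vanishes where $v\geq\lambda$ and equals $1$ where $v\leq\lambda/2$.
Since $v$ is $M$-Lipschitz, Markov's inequality gives, for any probability density $m$,
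\begin{equation}
\label{eqn:cutoff}
m(\chi_\lambda<1)\leq\frac{2\,\E_mv}{\lambda},\qquad
\E_m|\nabla\chi_\lambda|\leq\frac{4M\,\E_mv}{\lambda^2}.
\end{equation}

The next lemma compares a smooth function $f$ with a Lipschitz convex function $g$ on $K$. Define
$g^*(y)=\max_{z\in K}(z\cdot y-g(z))$ for $y\in\R^n$, and let $\Omega$ be the set of interior points of $K$ at which $\nabla^2f\succ0$.
On $\Omega$ the map $\nabla f$ is a local diffeomorphism, so preimages of null sets are null.
Thus for almost every $x\in\Omega$ we may define
\[
T(x)=\nabla g^*(\nabla f(x))\in K,\qquad d(x)=T(x)-x .
\]
In words, $T(x)$ is the point at which $g$ has the slope that $f$ has at $x$.

\begin{lemma}
\label{lem:transport}
Let $p\geq0$ be bounded and measurable and let $q>0$ be continuous, both on $K$, with
$(\nabla f)_\#p\leq(\nabla g)_\#q$. If $\zeta\geq0$ is Lipschitz on $K$ and vanishes almost everywhere outside $\Omega\cap\{p>0\}$, then
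\[
\int_{\{\zeta>0\}}\zeta\,\ln\frac{p}{q\circ T}\;\leq\;-\int_{\{\zeta>0\}}\nabla\zeta\cdot d .
\]
\end{lemma}
\begin{proof}
If $g$ is differentiable at an interior point $z$, and $g^*$ is differentiable at $\nabla g(z)$, then
$\nabla g^*(\nabla g(z))=z$. Restricting the hypothesis to the slopes at which $g^*$ is differentiable, and applying $\nabla g^*$,
therefore gives $T_\#(p\ind_\Omega)\leq q$.

Cover $\Omega$ by countably many balls contained in it. On each ball $O$, the map $\nabla f$ is a diffeomorphism onto its image, and
$\nabla g^*$ sends the density $(\nabla f)_\#(p\ind_O)$ to a density that is at most $q$.
By (T1) and a change of variables, almost everywhere on $\Omega\cap\{p>0\}$,
\[
p(x)\leq q(T(x))\det A(x),\qquad\text{where } A(x)=D^2g^*(\nabla f(x))\,\nabla^2f(x).
\]
As a product of two positive semidefinite matrices, $A(x)$ has nonnegative real eigenvalues.
Hence $\ln(p/q\circ T)\leq\tr A-n$.

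Now replace $g^*$ by its mollification at scale $r$, and let $T_r$ and $A_r$ be the resulting maps.
Then $T_r$ is smooth, takes values in $K$, and has divergence $\tr A_r$.
At a boundary point $x$ of $K$, the vector $T_r(x)-x$ has nonpositive outward component, by convexity.
The divergence theorem gives
\[
\int_K\zeta\,(\tr A_r-n)\leq-\int_K\nabla\zeta\cdot(T_r(x)-x).
\]
Let $r\to0$. On the left, $\zeta\,\tr A_r\geq0$, so Fatou's lemma applies. On the right, $\nabla\zeta=0$ almost everywhere on $\{\zeta=0\}$,
and bounded convergence applies.
\end{proof}

As a first application, local convexity on most of a convex body implies closeness to a convex function.

\begin{lemma}
\label{lem:function}
Let $K\subseteq B_M$ be a convex body with $\E_{\nu_K}v\leq b$, where $0<b\leq1$.
Then some Lipschitz convex $g$ on $K$ has $\E_{\nu_K}|F-g|\lesssim b^{1/4}$.
\end{lemma}
\begin{proof}
Write $\nu=\nu_K$, $\lambda=b^{1/4}$, $\chi=\chi_\lambda$, and $f=F+\lambda|x|^2$. Then $\nabla^2f\succ0$ where $\chi>0$.
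By (T1), choose $g$ with $(\nabla g)_\#\nu=(\nabla f)_\#\nu$. Apply Lemma~\ref{lem:transport} with
$p=q=e^{-V}$ and $\zeta=\chi e^{-V}$. Since $V(T(x))-V(x)=\nabla V(x)\cdot d+t|d|^2/2$, the terms containing $\nabla V$ cancel, leaving
\[
\frac t2\,\E_\nu\big[\chi|d|^2\big]\leq2M\,\E_\nu|\nabla\chi|\lesssim b^{1/2}
\]
by \eqref{eqn:cutoff}. Couple $X,X'\sim\nu$ so that $\nabla f(X)=\nabla g(X')$.
On the event $\chi(X)>0$ we have $X'=T(X)$ almost surely. Thus
\[
\E|X-X'|^2\leq\E_\nu[\chi|d|^2]+4M^2\nu(\chi<1)\lesssim b^{1/2}.
\]
By \eqref{eqn:smooth}, $\E_\nu|\nabla g-\nabla f|=\E|\nabla f(X)-\nabla f(X')|\lesssim b^{1/4}$.
Also $|\nabla f-\nabla F|\leq2\lambda M$ on $K$. Add a constant to $g$ so that $F-g$ has median zero, and apply (T2).
\end{proof}

We next carry out the voting step. Its hypothesis on $v$ is weighted by $e^{-F}$, so it gives essentially no information deep inside a hole.

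\begin{lemma}
\label{lem:vote}
Let $K\subseteq B_M$ be a convex body with
\[
\nu_K(F>\ell+2)\leq\eta^{1/20},\qquad\E_{\nu_K}[ve^{-F}]\leq100M\eta .
\]
Then there is a convex body $K'\subseteq K$ with
\[
\nu_K(K\setminus K')\lesssim\eta^{1/20},\qquad\nu_{K'}(F>\ell+4)\leq\eta^{1/4}.
\]
\end{lemma}
\begin{proof}
We may assume that $K$ has smooth boundary: pass to a smooth convex body inside $K$ of measure at least $1-\eta$,
which at most doubles the bounds in the hypothesis. Write $\nu=\nu_K$, $\delta=\eta^{1/20}$, $\lambda=\eta^{1/4}$, and $\chi=\chi_\lambda$.
Since $F\leq\ell+2$ somewhere on $K$, we have $F\lesssim1$ throughout $K$.

Fix a smooth convex $\psi$ that vanishes on $(-\infty,\ell+2]$ and has $\psi(\ell+3)\geq2$, $0\leq\psi'\leq4$, and $\psi''=O(1)$. Put
\[
f=\psi(F)+3\lambda|x|^2,\qquad H=\nabla^2f\succeq(6\lambda-4v)I .
\]
Thus $H\succ0$ where $\chi>0$. Let $m$ be the probability measure proportional to $e^{-f}\nu$.
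In this proof, $\E$ means expectation under $m$. Since $f\leq1$ on $K\cap\{F\leq\ell+2\}$, we have $\int e^{-f}d\nu\geq1/4$.
Moreover $e^{-f}\leq e^{\ell+3}e^{-F}$, and $\nu\lesssim m$ on $\{F\leq\ell+4\}$. With \eqref{eqn:cutoff}, we get
\begin{equation}
\label{eqn:m-bounds}
\E v\lesssim\eta,\qquad m(\chi<1)\lesssim\eta^{3/4},\qquad\E|\nabla\chi|\lesssim\eta^{1/2}.
\end{equation}

\medskip\noindent\emph{The vote.}
Let $\mathcal G$ be the class of convex $g:K\to[0,\infty)$ with Lipschitz constant at most $\max_K|\nabla f|$.
For $g\in\mathcal G$, define
\[
w_g(x)=\max_{z\in K}\big(f(x)+\nabla f(x)\cdot(z-x)-g(z)\big)=g^*(\nabla f(x))-x\cdot\nabla f(x)+f(x).
\]
This is the amount by which the tangent plane at $x$ must be lowered to lie below $g$.
We weigh the overruled votes against the mass that $g$ removes, by minimizing
\[
J(g)=e^3\int(w_g)_+\,e^{-f}d\nu+\int(1-e^{-g})\,d\nu .
\]
For $g=0$ we have $w_0\leq f+2M|\nabla f|\lesssim\lambda+\ind[F>\ell+2]$, so $J(0)\lesssim\delta$.
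Any $g$ with $J(g)\leq J(0)$ has $\min g\leq1$. By the Arzel\`a--Ascoli theorem, a minimizer $g$ exists.
Write $w=w_g$. It is Lipschitz, and
\begin{equation}
\label{eqn:w-bounds}
w\leq w_0\lesssim1,\qquad\E w_+\lesssim\delta,\qquad\nu(g>1)\lesssim\delta .
\end{equation}
We will show that $K'=\{x\in K:g(x)\leq1\}$ has the required properties. The first of them is already in \eqref{eqn:w-bounds}.

For bounded continuous $\xi:\R^n\to[0,\infty)$ and $s>0$, consider
\[
g_s(z)=\max\Big\{g(z),\ \max_{y\in\nabla f(K)}\big(z\cdot y-g^*(y)+s\xi(y)\big)\Big\}\in\mathcal G .
\]
Then $w_{g_s}\leq w-s\,\xi(\nabla f)$ and $0\leq g_s-g\leq s\|\xi\|_\infty$.
If $g_s(z)>g(z)$, the maximizing $y$ is an $s\|\xi\|_\infty$-subgradient of $g$ at $z$.
At an interior point of differentiability, such subgradients converge to $\nabla g(z)$ as $s\to0$.
Hence $\limsup_{s\to0}(g_s-g)/s\leq\xi(\nabla g)$ almost everywhere.
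Dividing $J(g_s)-J(g)\geq0$ by $s$ and letting $s\to0$ gives
\[
e^3\int_{\{w>0\}}\xi(\nabla f)\,e^{-f}d\nu\leq\int\xi(\nabla g)\,e^{-g}d\nu .
\]
So Lemma~\ref{lem:transport} applies with $p=e^{3-f-V}\ind[w>0]$ and $q=e^{-g-V}$.
Almost everywhere on $\Omega$, the formula for $w$ gives $\nabla w=Hd$ and $g(T)=f+\nabla f\cdot d-w$.
By convexity of $V$, it follows that
\begin{equation}
\label{eqn:log-ratio}
\ln\frac{p}{q\circ T}\geq3-w+\nabla(f+V)\cdot d\qquad\text{a.e.\ on }\Omega\cap\{w>0\}.
\end{equation}

\medskip\noindent\emph{Setting aside small components.}
The measure $m$ may have small, nearly disconnected pieces whose votes are overruled. We remove them with a second cutoff.
Let $P_s$ and $\Lop$ be as in (T3), with $U=f+V$, so that $\kappa\lesssim1$. Put
\[
\tau=1+t^{-1}\ln(1/\eta),\qquad a=P_{2\tau}w_+,\qquad\omega=\chi\cdot\clip(2-a).
\]
Let $I(s)=\E|\nabla P_sw_+|^2$. For $s\geq1$, (T3) gives $\|\nabla P_sw_+\|_\infty\lesssim1$ and
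\[
I'(s)=-2\,\E(\Lop P_sw_+)^2\leq-2t\,I(s)+8\|\nabla P_sw_+\|_\infty^2\,\E v .
\]
By \eqref{eqn:m-bounds} and Gr\"onwall's inequality, $\E|\nabla a|^2=I(2\tau)\lesssim\eta$.
Also $m(a>1)\leq\E a=\E w_+$. Therefore
\begin{equation}
\label{eqn:omega}
\E|\nabla\omega|\lesssim\eta^{1/2},\qquad m(\omega<1)\lesssim\delta,\qquad a<2\text{ wherever }\omega>0 .
\end{equation}

\medskip\noindent\emph{Almost no remaining vote is overruled.}
Define
\[
\phi=\omega w_+,\qquad Q=\E[\omega^2w_+],\qquad D=\E\big[\omega^2\,\ind[w>0]\,d^{\top}Hd\big].
\]
We will show $Q\lesssim\eta^{1/3}$ by bounding $D$ from both sides. Below, $e_1,e_2,e_3$ denote errors that are $\lesssim\eta^{1/3}$.

First, apply Lemma~\ref{lem:transport} with $\zeta=\omega^2w_+e^{-f-V}$, and use \eqref{eqn:log-ratio}.
The terms containing $\nabla(f+V)$ cancel, leaving
$\E[\omega^2w_+(3-w)]\leq-\E[\nabla(\omega^2w_+)\cdot d]$.
By $\nabla w=Hd$, $|d|\leq2M$, and \eqref{eqn:omega}, this reads
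\begin{equation}
\label{eqn:upper}
D+3Q\leq\E\phi^2+e_1 .
\end{equation}

Second, let $k=\int_0^\tau P_s\phi\,ds$. Then $-\Lop k=\phi-P_\tau\phi$, and $\|\nabla k\|_\infty\lesssim\ln(1/\eta)$ by (T3).
We have $\nabla\phi=\omega\,\ind[w>0]Hd+w_+\nabla\omega$, and $H\succ0$ where $\chi>0$.
The Cauchy--Schwarz inequality for $H$ and \eqref{eqn:omega} give
\begin{align*}
2\,\E[\phi(\phi-P_\tau\phi)]=2\,\E[\nabla\phi\cdot\nabla k]
&\leq D+\E\big[\ind[\chi>0]\,\nabla k^{\top}H\nabla k\big]+e_2\\
&\leq D+\E(\phi-P_\tau\phi)^2+e_3 .
\end{align*}
The last step removes the indicator using \eqref{eqn:m-bounds}, and then applies (T3) with $H\preceq\nabla^2U$.
Rearranging, $\E\phi^2\leq D+\E(P_\tau\phi)^2+e_3$.

Let $(X,X')$ be the stationary diffusion at times $0$ and $2\tau$. This pair is exchangeable, and
$\omega(X)\omega(X')\leq\frac12(\omega(X)^2+\omega(X')^2)$. Hence
\[
\E(P_\tau\phi)^2=\E[\phi(X)\phi(X')]\leq\E\big[\omega(X)^2w_+(X)w_+(X')\big]=\E[\omega^2w_+a]\leq2Q .
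\]
Thus $\E\phi^2\leq D+2Q+e_3$. Adding this to \eqref{eqn:upper} gives $Q\leq e_1+e_3\lesssim\eta^{1/3}$.

\medskip\noindent\emph{Bounding the holes.}
If $x\in K'$ and $F(x)>\ell+3$, then $w(x)\geq f(x)-g(x)\geq1$. Let $z=\omega^2\,\clip(\ell+4-F)$. Almost everywhere on $K'$,
\[
|\nabla z|\leq\big(2|\nabla\omega|+3M^2\omega^2w_+\big)\,\ind[F\leq\ell+4].
\]
Since $\nu\lesssim m$ on $\{F\leq\ell+4\}$ and $\nu(K')\geq1/2$, we obtain $\E_{\nu_{K'}}|\nabla z|\lesssim\eta^{1/3}$.
On the other hand, $z=1$ wherever $F\leq\ell+2$ and $\omega=1$. By the hypothesis and \eqref{eqn:omega}, the complement of that set has $\nu$-measure $\lesssim\delta$.
So $z$ has median $1$ under $\nu_{K'}$, and (T2) yields
\[
\nu_{K'}(F>\ell+4)\leq\E_{\nu_{K'}}|z-1|\lesssim\eta^{1/3}.
\]
For large $c$, this is at most $\eta^{1/4}$.
\end{proof}

Alternating the last two lemmas, we can grow a convex body until it carries nearly all of $\pi_{t,\theta}$.

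\begin{lemma}
\label{lem:grow}
Suppose $\pi=\pi_{t,\theta}$ satisfies
\begin{equation}
\label{eqn:good}
\pi(F>\ell)\leq10\alpha,\qquad\E_\pi v\leq20M\eta,\qquad\Gamma(\pi)\leq1/M .
\end{equation}
If some convex body $K\subseteq B_M$ has $\pi(K)\geq1/4$ and $\nu_K(F>\ell+4)\leq2\eta^{1/4}$,
then some convex body $\widetilde K\subseteq B_M$ has $\pi(\widetilde K)\geq1-9/M$ and $\nu_{\widetilde K}(F>\ell+4)\leq\eta^{1/4}$.
\end{lemma}
\begin{proof}
We begin with two comparisons. Let $L$ be a convex body with $\pi(L)\geq1/5$ and $\nu_L(F\leq\ell+5)\geq1/2$.
Since $F\geq0$, the ratio of $\int_Le^{-V}$ to $\int e^{-F-V}$ lies between $1/5$ and $2e^{\ell+5}$. Hence
\begin{equation}
\label{eqn:compare}
\E_{\nu_L}[ve^{-F}]\leq100M\eta,\qquad\pi(A)\lesssim\nu_L(A)\ \text{ for all measurable }A\subseteq L .
\end{equation}

Next we show that $K$ is not too thin. Integration by parts gives
$\E_\pi|\nabla(F+V)|^2=\E_\pi\Delta(F+V)\leq2nM^8$. Each one-dimensional marginal of $\pi$ therefore has density at most
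$\int|\nabla\pi|\leq M^5$. So $K$ has width at least $M^{-5}/4$ in every direction.
The distance from the centroid of a convex body to any supporting hyperplane is at least $1/(n+1)$ of the corresponding width.
Thus $K$ contains the ball of radius $M^{-6}$ about its centroid.

Let $K^+$ be the dilate of $K$ about the centroid by the factor $1+M^{-13}$. It contains $K+B_{M^{-19}}$.
There is then an $M^{19}$-Lipschitz $z:\R^n\to[0,1]$ that equals $1$ on $K$ and $0$ outside $K^+$. By \eqref{eqn:good},
\[
\tfrac14\big(1-\pi(K^+)\big)\leq\Var_\pi(z)\leq2M^{43}\,\pi(K^+\setminus K)+1/M .
\]
Consequently,
\begin{equation}
\label{eqn:progress}
\pi(K^+)\geq1-8/M\qquad\text{or}\qquad\pi(K^+)\geq\pi(K)+M^{-44}/2 .
\end{equation}

Let $L=K^+\cap B_M$, which contains $K$. The dilation moves points of $K$ by at most $2M^{-12}$.
So it changes $F$ by less than $1$, and it changes the measure $e^{-V}dx$ by a factor of at most $2$.
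Thus $\nu_L(F>\ell+5)\leq4\eta^{1/4}$. Together with \eqref{eqn:compare} and $v\leq M$, this gives $\E_{\nu_L}v\lesssim\eta^{1/4}$.
By Lemma~\ref{lem:function}, some Lipschitz convex $g$ on $L$ has $\nu_L(|F-g|>1)\lesssim\eta^{1/16}$.

Put $L'=\{x\in L:g(x)\leq\ell+1\}$. Using \eqref{eqn:compare} and $\{F\leq\ell\}\subseteq B_M$, we get
\[
\pi(L')\geq\pi(K^+)-10\alpha-\alpha/2\geq1/5 .
\]
By \eqref{eqn:compare} again, $1\lesssim\nu_L(L')$, and hence $\nu_{L'}(F>\ell+2)\lesssim\eta^{1/16}$.
For large $c$ this is at most $\eta^{1/20}$. So \eqref{eqn:compare} also holds for $L'$, and Lemma~\ref{lem:vote} applies to $L'$.
It gives a convex body $K'\subseteq L'$ with
\[
\nu_{K'}(F>\ell+4)\leq\eta^{1/4},\qquad\pi(K')\geq\pi(K^+)-11\alpha .
\]
In the first case of \eqref{eqn:progress}, take $\widetilde K=K'$. In the second, $\pi(K')\geq\pi(K)+\alpha$, and we repeat
the argument with $K'$ in place of $K$. The second case can occur at most $1/\alpha$ times.
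\end{proof}

It remains to find a body to start from, and to remove the weight $e^{-V}$.

\begin{proof}[Proof of Lemma~\ref{lem:no}]
Let $X\sim\mu$, let $W$ be an independent Brownian motion, and set $\theta_j=t_jX+W_{t_j}$.
Write $V_j=V_{t_j,\theta_j}$ and $\pi_j=\pi_{t_j,\theta_j}$, so that $V_0=0$ and $\pi_0=\mu$.
Then $\pi_j$ is the conditional law of $X$ given $\theta_1,\ldots,\theta_j$, so integrals against $\pi_j$ are martingales.

By (b), $\mu(F>\ell)\leq\alpha$ and $\E_\mu v\leq2M\eta$. By Doob's maximal inequality, the first two bounds of
\eqref{eqn:good} hold for all $j$ with probability at least $4/5$. By (c), Markov's inequality, and a union bound,
the third holds for all $1\leq j\leq N$ with probability at least $1-3/M$.
Gaussian tail bounds show that, with probability at least $0.99$, $|X|\leq M$ and all increments $W_{t_j}-W_{t_{j-1}}$ have length at most $M^{-3/2}$.
In that case \eqref{eqn:admissible} holds for all $1\leq j\leq N$, and
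\begin{equation}
\label{eqn:adjacent}
|V_j-V_{j-1}|\leq2M^{-1/2}\quad\text{on }B_M .
\end{equation}
Finally, $\E|X-\theta_N/t_N|^2=nM^{-8}$. So with probability at least $0.99$, the ball of radius $M^{-3}$ about $\theta_N/t_N$ has $\pi_N$-measure at least $1/2$.
Fix an outcome for which all of these events hold.

That ball meets $\{F\leq\ell\}$, so it lies in $B_M\cap\{F\leq\ell+1\}$. It is therefore a valid starting body for Lemma~\ref{lem:grow} at index $N$.
Suppose now that $K$ satisfies the conclusion of that lemma at an index $j\geq1$.
By \eqref{eqn:adjacent} and $\pi_{j-1}(B_M)\geq1-10\alpha$,
\[
\pi_{j-1}(K)\geq(1-10\alpha)\,e^{-4/\sqrt M}\,\pi_j(K)\geq1-5/\sqrt M .
\]
Replacing $V_j$ by $V_{j-1}$ changes $\nu_K$ by a factor of at most $2$.
So if $j\geq2$, then $K$ is a valid starting body at index $j-1$.
By downward induction, we obtain a body $K$ satisfying the conclusion at index $1$, and it has $\mu(K)\geq1-5/\sqrt M$.

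With the weight $V_1$, \eqref{eqn:compare} gives $\E_{\nu_K}v\lesssim\eta^{1/4}$. Let $g$ be the convex function from Lemma~\ref{lem:function}, and put
\[
C=\{x\in K:g(x)\leq1/2\},\qquad E=\{x\in K:|F(x)-g(x)|>1/4\}.
\]
The measure $\nu_K$ is within a factor $2$ of uniform on $K$. Also $\vol(K)\lesssim\vol(S)$, since $u\geq e^{-\ell-4}$ on most of $K$ and $\int u=\vol(S)$.
Hence $\vol(E)\leq\vol(S)/M$ for large $c$.
On $C\setminus E$ we have $u\geq e^{-3/4}>1/3$. On $K\setminus(C\cup E)$ we have $1-u\geq1-e^{-1/4}>1/5$. By \eqref{eqn:ns},
\begin{align*}
\vol(C\setminus S)&\leq\vol(E)+3\,\NS(S)\vol(S),\\
\vol((S\cap K)\setminus C)&\leq\vol(E)+5\,\NS(S)\vol(S),\\
\vol(S\setminus K)&\leq\big(1-\mu(K)+\NS(S)\big)\vol(S).
\end{align*}
Since $C$ is convex, (a) gives $\dist(S)\leq9\eps/20+7/\sqrt M<\eps/2$.
\end{proof}

\section{Testing Convex Sets}
\label{sec:tester}

The tester checks the three conditions of Lemma~\ref{lem:no}. We first describe its subroutines, for a set $S\subseteq B_{3n}$.
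A sample from $\mu$ costs one call to the random oracle.

\medskip\noindent\emph{Probes.}
The values $u(x)$, $\nabla u(x)$, and $\nabla^2u(x)$ are the expectations of $\ind[x+\sigma G\in S]$ multiplied by
$1$, $G/\sigma$, and $(GG^{\top}-I)/\sigma^2$, respectively. These variables have second moments $\lesssim1$.
A \emph{probe} at $x$ forms their empirical averages and substitutes them into
\[
\nabla F=-\nabla u/u,\qquad\nabla^2F=\nabla u\nabla u^{\top}/u^2-\nabla^2u/u,
\]
returning zero for both if the estimate of $u$ is zero.
Call the probe \emph{accurate} if it estimates $u(x)$ to within $\eta^4$ and, in case $u(x)\geq\eta^3$,
it also estimates $\nabla F(x)$ and $\nabla^2F(x)$ to within $\eta/2$.
By Chebyshev's inequality, $\eta^{-O(1)}$ membership queries make a probe accurate with probability at least $1-\eta^2$.

\medskip\noindent\emph{Walks.}
Let $h=M^{-80}$. Given $V=V_{t,\theta}$, a \emph{walk} consists of $M^{85}$ steps of the form
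\[
x\;\leftarrow\;x-h\big(\widehat{\nabla F}(x)+\nabla V(x)\big)+\sqrt{2h}\,G ,
\]
each with a fresh probe and a fresh $G$. It simulates the diffusion $dX_s=-\nabla(F+V)(X_s)\,ds+\sqrt2\,dW_s$ up to time $M^5$.
This diffusion is reversible for $\pi_{t,\theta}$.

\medskip\noindent\emph{Guesses.}
Draw $y$ from the density proportional to $e^{-V/(1+t\sigma^2)}\ind_S$, and output a Gaussian point with mean
$(y+\sigma^2\theta)/(1+t\sigma^2)$ and covariance $\sigma^2I/(1+t\sigma^2)$. Completing the square shows that the output has law $\pi_{t,\theta}$.
A \emph{guess} carries this out using the sampler in (T4), with error $M^{-29}$ and with its time limit enforced.
If $S$ fails the assumptions of (T4), a guess is simply some point computed from $t$, $\theta$, membership queries, and fresh randomness.

\medskip
On an arbitrary input $S$, the tester proceeds as follows.
\begin{enumerate}
\item Draw $c_0n^2$ samples, and change coordinates affinely so that their empirical mean is $0$ and their empirical covariance is $I$.
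From now on, output \reject{} if the random oracle returns a point outside $B_{3n}$, and treat all points outside $B_{3n}$ as nonmembers.
\item Draw $\lceil100/\eps\rceil$ points from $\mu$, and output \reject{} if any is not in $S$.
\item For each $s\in\{\alpha,\eta\}$, probe $\lceil5/s\rceil$ points drawn from $\mu$. Output \reject{} if any estimate of $u$ is below $2s^3$,
or if any estimate of $\nabla^2F$ has an eigenvalue below $-\eta/2$.
\item For each $1\leq j\leq N$, repeat the following \emph{trial} $M^{14}$ times. Draw $X\sim\mu$ and set $\theta=t_jX+\sqrt{t_j}\,G$.
Output \reject{} if $|\theta|>M^{11}$. Make a guess $Z$ for $V_{t_j,\theta}$. Run one walk from $X$ and one from $Z$,
with independent probes but with the same vector $G$ in each step. Output \reject{} if they end at distance more than $h$.
\item If no step has rejected, output \accept.
\end{enumerate}

The idea of step 4 is that the walk from $Z$ knows nothing about $X$ beyond $\theta$.
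It can reliably meet the walk from $X$ only if that walk forgets where it started. To make this precise, define
\[
\err(\pi)=M^{-29}+M^{85}\big(\pi(u<\eta^3)+\eta\big).
\]

\begin{lemma}
\label{lem:walk}
Let $S\subseteq B_{3n}$ and $\pi=\pi_{t_j,\theta}$, where $1\leq j\leq N$.
\begin{enumerate}
\item[(i)] A walk from $X\sim\pi$ can be coupled with the diffusion from $X$ so that, with probability at least $1-\err(\pi)$,
they agree at all multiples of $h$, and every probe is accurate and is made at a point with $u\geq\eta^3$.
\item[(ii)] If $r(\theta)$ is the probability that a trial with index $j$ rejects, given $\theta$, then $\Gamma(\pi)\leq r(\theta)+\sqrt h+\err(\pi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The drift is $2M^8$-Lipschitz. By reversibility, the stationary diffusion satisfies $\E|X_{s+r}-X_s|^2\leq2nr$.
Call a walk \emph{exact} if it uses the true gradients. By Girsanov's theorem, the relative entropy of the
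diffusion, observed at multiples of $h$, with respect to the exact walk is at most
\[
\frac14\int_0^{M^5}(2M^8)^2\,\E\big|X_s-X_{h\lfloor s/h\rfloor}\big|^2ds\leq M^{22}h .
\]
By Pinsker's inequality, the two can be coupled, from the same $X$, to agree except with probability $M^{-29}$.
By stationarity, the diffusion begins some step in $\{u<\eta^3\}$ with probability at most $M^{85}\pi(u<\eta^3)$.
From any point with $u\geq\eta^3$, an accurate probe shifts the mean of the next step by at most $h\eta/2$.
So a step of the actual walk can be coupled to have an accurate probe, and to agree with a step of the exact walk,
except with probability $\eta^2+\eta\sqrt h\leq\eta$. A union bound proves (i).

For (ii), we may assume $|\theta|\leq M^{11}$, as otherwise $r(\theta)=1$. Condition on $\theta$.
Let $Q_x$ be the law of the endpoint of a walk from $x$. Let $Q_*$ be the law of the endpoint of the walk from $Z$, which does not depend on $X$.
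Before the last noise vector is drawn, the two endpoints are Gaussian with covariance $2hI$, and their difference is already determined.
If that difference has length at most $h$, the two Gaussians are within total variation distance $\sqrt h$. Hence
$\E\,d_{\rm TV}(Q_X,Q_*)\leq r(\theta)+\sqrt h$.

Let $P_s$ be the semigroup of the diffusion. By (i), every Lipschitz $z:\R^n\to[0,1]$ satisfies
\[
\Var_\pi(P_{M^5}z)\leq\E_\pi\big|P_{M^5}z-\E_{Q_*}z\big|\leq r(\theta)+\sqrt h+\err(\pi).
\]
The Dirichlet energy is nonincreasing along a reversible semigroup, so
\[
\Var_\pi(z)-\Var_\pi(P_{M^5}z)=2\int_0^{M^5}\E_\pi|\nabla P_sz|^2ds\leq2M^5\,\E_\pi|\nabla z|^2 .
\]
Adding the last two bounds proves (ii).
\end{proof}

We can now prove that the tester is correct.

\begin{theorem}
\label{thm:tester}
The procedure above accepts every convex $S$ with probability at least $\frac9{10}$, and rejects every $S$ with $\dist(S)\geq\eps$
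with probability at least $\frac23$.
\end{theorem}
\begin{proof}
The map in step 1 is almost surely well defined and invertible. It preserves convexity and $\dist(S)$.

Suppose $S$ is convex, and consider coordinates in which it has mean $0$ and covariance $I$.
By (T4) and Chebyshev's inequality, with probability at least $0.99$, the empirical mean and covariance both have error at most $1/10$.
Then $B_{1/2}\subseteq S\subseteq B_{3n}$ after step 1. Assume this holds.
By Lemma~\ref{lem:yes}, step 2 rejects with probability less than $0.01$.
In step 3, a point causes rejection only if its probe is inaccurate or $u<3s^3$ there.
This has probability at most $\eta^2+6s^{3/2}$, so step 3 also rejects with probability less than $0.01$.

Consider a trial in step 4. Averaging over $\theta$, Lemma~\ref{lem:yes} gives $\E\,\err(\pi)\leq2M^{-29}$ for large $c$.
Given $\theta$, the point $X$ has law $\pi$, and the law of $Z$ is within $M^{-29}$ of $\pi$.
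By Lemma~\ref{lem:walk}(i) and Gaussian tail bounds, except with probability $6M^{-29}$, we have $|\theta|\leq M^{11}$ and $|X|,|Z|\leq M$,
and every gradient estimate in both walks has error at most $\eta/2$.
Since $F$ is convex, $t_jI\preceq\nabla^2(F+V)\preceq2M^8I$. So the map $x\mapsto x-h\nabla(F+V)(x)$ is $(1-ht_j)$-Lipschitz.
The final distance between the walks is then at most
\[
2Me^{-t_jM^5}+\eta/t_j\leq2Me^{-M}+M^4\eta\leq h .
\]
There are $M^{26}$ trials, so step 4 rejects with probability less than $0.01$. This proves the first claim.

For the second claim, fix the outcome of step 1, and suppose the conditional probability of acceptance exceeds $1/3$.
We show that $\dist(S)<\eps$. Let $S_0=S\cap B_{3n}$. The samples drawn in step 2 force $\vol(S\setminus S_0)\leq\frac\eps4\vol(S)$.
A sample outside $B_{3n}$ causes rejection, so steps 2--5 also accept $S_0$ with probability more than $1/3$.
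We check that $S_0$ satisfies the conditions of Lemma~\ref{lem:no}.

If (a) failed, step 2 would be passed with probability at most $e^{-5}$.
If (b) failed, step 3 would be passed with probability at most $e^{-4}$, since an accurate probe at a point that is not $s$-regular causes rejection.
Likewise, for each $j$, a trial must reject with probability at most $2M^{-14}$, as otherwise step 4 would be passed with probability at most $e^{-2}$.
By (b), $\E\,\pi_{t_j,\theta}(u<\eta^3)=\mu(u<\eta^3)\leq\eta$. Averaging Lemma~\ref{lem:walk}(ii) over $\theta$ gives
\[
\Gamma_j\leq2M^{-14}+M^{-40}+M^{-29}+2M^{85}\eta\leq3M^{-14},
\]
which is (c). Hence $\dist(S_0)<\eps/2$, and $\dist(S)<\eps/4+\eps/2<\eps$.
\end{proof}

Every step uses $M^{O(1)}$ oracle calls and operations, and $M=(n/\eps)^{O(1)}$. Theorem~\ref{thm:main} follows.

\section{Log-Concave Densities}
\label{sec:density}

We now derive Theorem~\ref{thm:density}, using the classical approximation of a log-concave density by a marginal of a convex body.

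\begin{proof}[Proof of Theorem~\ref{thm:density}]
Draw $x_0\sim p$, and define $W(x)=\ln(p(x_0)/p(x))\in(-\infty,\infty]$. This can be evaluated without knowing the normalization of $p$.
Let $k=\lceil10^5n/\eps\rceil$ and
\[
S=\big\{(x,y)\in\R^n\times\R^k:\ |y|\leq1-W(x)/k\big\}.
\]
Membership in $S$ takes one evaluation of $p$. The fiber over $x$ has volume proportional to $(1-W(x)/k)_+^k\leq e^{-W(x)}$.
So we can sample uniformly from $S$ as follows: draw $x\sim p$, keep it with probability $(1-W(x)/k)_+^ke^{W(x)}$, and choose $y$ uniformly in its fiber.
Let $r$ be the probability that a draw is discarded, given $x_0$.

The algorithm first makes $\lceil4/\eps\rceil$ such draws, and rejects if any is discarded.
It then runs the tester of Theorem~\ref{thm:tester} on $S$ with parameter $\eps/2$.
It also rejects if the number of draws ever exceeds $100$ times that tester's query bound.

Suppose $p$ is log-concave. Then $S$ is convex. The probability of keeping $x$ is at least $1-W(x)^2/k$:
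this follows from $\ln(1-s)\geq-s-s^2$ when $|W(x)|\leq k/2$, and is trivial otherwise.
Every log-concave density on $\R^n$ has $\Var_p(\ln p)\leq n$ \cite{FMW16}. Thus $\E r\leq2n/k$, and $r\leq\eps/500$ with probability at least $0.99$.
In that case the two additional rejection rules fire with total probability below $0.03$. So the algorithm accepts with probability more than $2/3$.

Suppose instead that $p$ is $\eps$-far from every log-concave density. If $r>\eps/2$, the initial draws cause rejection with probability at least $1-e^{-2}$.
If $r\leq\eps/2$, the $x$-marginal of the uniform distribution on $S$ is within $\eps/2$ of $p$.
A convex $C$ with $\vol(S\triangle C)<\frac\eps2\vol(S)$ would have uniform distribution at distance less than $\eps/2$ from that of $S$.
Its $x$-marginal would be log-concave, by Pr\'ekopa's theorem, and at distance less than $\eps$ from $p$.
Hence $\dist(S)\geq\eps/2$, and the algorithm rejects with probability at least $2/3$.
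\end{proof}

\section{Open Problem on the Exponent of Convexity Testing}

Theorem~\ref{thm:main} shows that the query complexity is polynomial, but the exponent it gives is very large.
Much of the loss comes from the worst-case derivative bounds \eqref{eqn:smooth}, and from simulating the diffusion with very short steps.\\

\noindent{\bf Open Problem:} For constant $\eps$, what is the optimal dependence on $n$ in the query complexity of testing convexity with membership and random oracles?\\

It would also be interesting to know whether polynomially many calls suffice with one-sided error.
When our tester rejects, it has statistical evidence against convexity, but it need not have found a nonmember in the convex hull of known members.

\section*{Bibliography}
\begingroup
\renewcommand{\section}[2]{}
\endgroup

\end{document}
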